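\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\VV}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\sL}{\mathscr L}
\newcommand{\sD}{\mathscr D}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bh}{\mathbf h}
\newcommand{\bt}{\mathbf t}
\newcommand{\bW}{\mathbf W}
\newcommand{\rH}{\mathrm H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
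\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Special values of rigid meromorphic cocycles]{The special values of rigid meromorphic cocycles\\ for Bianchi and Hilbert modular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Darmon, Gehrmann and Lipnowski conjecture that rigid meromorphic cocycles for orthogonal groups take algebraic values at special points. For a class of groups in four variables which includes the Bianchi and Hilbert modular groups at an odd split prime $p$, this is proved, up to a fixed Hecke operator, at the unramified special points with totally real reflex field. The values obey a Shimura reciprocity law. At big ATR points the same law is proved up to $p$-adic powers of global units. The proof compares a logarithmic Kudla--Millson theta series with deformations of weight one forms that are ramified at Taylor--Wiles primes.
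\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $(V,Q)$ be a quadratic space over $\Q$ of signature $(4-s,s)$, with $s\in\{1,2\}$, and let $G$ be its spin group. If $s=2$, assume that $V$ is isotropic or has square discriminant. Thus $G$ is a form of $\SL_2$ over an imaginary quadratic field, or $\SL_2$ over a real quadratic field, or the square of the norm one group of an indefinite quaternion algebra. Let $p$ be an odd prime with $V\otimes\Q_p\simeq (M_2(\Q_p),\det)$. The isotropic lines in $V\otimes\C_p$ that are not orthogonal to any isotropic line of $V\otimes\Q_p$ form a rigid space $X_p\simeq\cH_p\times\cH_p$, the square of Drinfeld's upper half plane.

A vector $v\in V$ with $Q(v)>0$ determines a divisor $D_v=v^\perp$ on $X_p$, and a cycle $\Delta_v$ of codimension $s$ in the symmetric space $X_\infty$ of $G(\R)$. Let $\Gamma=G(\Q)\cap K^p$, with $K^p\subset G(\A^{p\infty})$ compact and open. Finitely many positive rationals $m_i$ and $K^p$-invariant Schwartz functions $\Phi_i:V\otimes\A^{p\infty}\to\Z$ define a \emph{Kudla--Millson divisor}. This is the class in the $s$-th cohomology of $\Gamma$ given on generic $s$-chains $\mathsf c$ in $X_\infty$ by
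\begin{equation}\label{eq:KM}
\sD(\mathsf c)=\sum_i\sum_{Q(v)=m_i}\Phi_i(v)\,(\mathsf c\cdot\Delta_v)\,D_v .
\end{equation}
Let $\cM^\times$ be the group of rigid meromorphic functions on $X_p$ whose divisor is a locally finite combination of the $D_v$. A \emph{rigid meromorphic cocycle} \cite{DGL} is a class $J\in\rH^s(\Gamma,\cM^\times)$ whose divisor has the form \eqref{eq:KM}.

A point $\tau\in X_p$ is \emph{special} if it is fixed by a maximal $\Q$-torus of $G$ of real rank $s$. The smallest rational subspace $V_1$ whose $\C_p$-span contains $\tau$ can then be identified with a quadratic extension $E$ of a totally real field $F$, in such a way that
\[
Q(x)=\Tr_{F/\Q}(ax\bar x),\qquad \langle x,\tilde\tau\rangle=\sigma(x)\qquad (x\in E).
\]
Here $a\in F^\times$, the vector $\tilde\tau$ spans $\tau$, and $\sigma:E\to\C_p$ is an embedding. The field $E$ is the \emph{reflex field} of $\tau$. Put $V_2=V_1^\perp$. The point is \emph{big} if $V_2=0$ and \emph{small} otherwise. When $s=2$, the field $E$ is always totally real. When $s=1$, it is real quadratic, imaginary quadratic, or quartic with one complex place, and $\tau$ is called a small RM, small CM, or big ATR point accordingly.

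Call $\tau$ \emph{unramified} if its torus splits over an unramified extension of $\Q_p$. Let $\cR$ be the set of positive rationals not represented by $V_2$. Call $J$ \emph{regular} at $\tau$ if the $m_i$ lie in $\cR$ and $J$ is given as a class with values in the subgroup $\cM^\times_\cR$ of functions whose divisor involves only vectors with $Q(v)\in\cR$. This condition is empty at big points. The torus meets $\Gamma$ in a group with a subgroup $U\simeq\Z^s$ of finite index, and the \emph{value} of $J$ at $\tau$ is
\[
J[\tau]:=(J|_U\cap[U])(\tau)\in\C_p^\times .
\]
A different choice of $U$ multiplies its logarithm by a non-zero rational number.

The main conjecture of Darmon, Gehrmann and Lipnowski \cite{DGL} predicts that $J[\tau]$ lies in a class field of $E$. It extends the conjecture of Darmon and Vonk \cite{DV} for real quadratic fields. The proofs reported in \cite{DGL} concern definite spaces, where the conjecture reduces to complex multiplication. In signature $(3,1)$, where there is no Shimura variety, the evidence has been numerical \cite{DGL,GGM}. Cocycles are constructed in \cite{DGL,GS}, and in \cite{Sp} the case of square discriminant is used to study the singular moduli of \cite{DV}. The first result of this paper is the following.

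\begin{thmA}
Let $J$ be a rigid meromorphic cocycle. There is a non-zero Hecke operator $\bt$, depending only on the level of $J$, such that $(\bt J)[\tau]$ is algebraic for every unramified special point $\tau$ with totally real reflex field at which $J$ is regular.
\end{thmA}

The level is defined in \S\ref{ss:conv}. The class $\bt J$ is again a rigid meromorphic cocycle. Its divisor is obtained from that of $J$ by applying a monic polynomial in the three-term operator of Lemma \ref{l:eichler}. Operators of this kind are also used to construct cocycles, as in \cite{GMX}.

Theorem A follows from a reciprocity law. Let $E^1$ be the group of elements of $E$ of relative norm one, and $E^1_+$ the subgroup of those that are positive at the real places. The group $E^1_f$ of finite id\`eles of relative norm one acts on the adelic points of $V_1$, and trivially on those of $V_2$. Let $K_E\subset E^1_f$ be the product of the full component at $p$ with the stabiliser of the $\Phi_i$. Through $y\mapsto y/\bar y$, the finite group
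\[
C=E^1_+\backslash E^1_f/K_E
\]
is a quotient of the id\`ele class group of $E$. The Artin map, normalised by arithmetic Frobenius elements, gives an isomorphism $\rec:C\to\Gal(H/E)$ for a class field $H$. Extend $\sigma$ to $H$. A character of $C$, or an element of a $C$-module, is \emph{odd} if the complex conjugation at each real place of $E$ acts by $-1$. For $t\in E^1_f$, let $t\sD$ be the divisor attached to $tK^pt^{-1}$ and the functions $t\Phi_i:v\mapsto\Phi_i(t^{-1}v)$. Write $\log$ for the $p$-adic logarithm with $\log p=0$.

\begin{thmB}
Let $\sD$ be a Kudla--Millson divisor. There is a non-zero Hecke operator $\bt$, depending only on its level, with the following property. Let $\tau$ be an unramified special point whose reflex field has a real place, with all $m_i\in\cR$. Then there are odd elements $\alpha\in H^\times\otimes\Q$ and $u\in\cO_H^\times\otimes\Q_p$ such that
\[
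\log\,(\bt J_t)[\tau]=\log\sigma\bigl(\rec(t)^{-1}(\alpha u)\bigr)
\]
for every $t\in E^1_f$ and every cocycle $J_t$ with divisor $t\sD$ that is regular at $\tau$. The element $\alpha$ is a unit above the primes of $F$ that split in $E$. If $E$ is totally real, then $u=1$.
\end{thmB}

Algebraicity is thus obtained at the small RM points of Bianchi groups, and at the special points of Hilbert modular groups, whose reflex fields include non-Galois totally real quartic fields. These theorems fall short of the full conjecture, even for the spaces considered here. They require the operator $\bt$, they determine a value only up to roots of unity and powers of $p$, and they do not treat ramified or small CM points. At big ATR points it is not shown that $u$ lies in $\cO_H^\times\otimes\Q$. Theorem B still has content there, since the units account for at most half of the $\Q_p$-dimension of the space of odd functions $C\to\Q_{p^2}$ in which the logarithms lie.

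The strategy comes from the work of Darmon, Pozzi and Vonk \cite{DPV} on the Dedekind--Rademacher cocycle: deform a Hilbert modular form of weight one, restrict the derivative to the diagonal, and take the ordinary projection. It was applied to CM points by Daas \cite{Da}, and Darmon and Vonk have announced an approach to the conjecture of \cite{DV} along these lines; the circle of ideas is surveyed in \cite{FLPSW}. That such derivatives have logarithms of algebraic numbers as Fourier coefficients goes back to \cite{DLR}. Derivatives of definite theta series play a related role in \cite{BDGR}.

Here the special values are limits of coefficients of a power series $\Theta(\Phi)$, which regularises the ill-defined sum
\[
\sum_{v\in U\backslash V}\sgn(v)\,\Phi(v)\log\langle v,\tilde\tau\rangle\,q^{Q(v)} .
\]
An archimedean analogue for real quadratic fields appears in \cite{CL}. For an odd character $\chi$ of $C$, put $\Theta_\chi=\sum_{t\in C}\chi(t)^{-1}\Theta(t\Phi)$. Given an embedding $\iota:\bar\Q\to\bar\Q_p$ and a $\Q_p$-linear map $\varphi:\Q_{p^2}\to\bar\Q_p$, put $\lg=\varphi\circ\log$ and
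\begin{equation}\label{eq:L}
\sL(y)=\sum_{g\in C}\chi(g)\lg\sigma(\rec(g)y)\qquad(y\in H^\times).
\end{equation}
Both $\varphi$ and $\sL$ are extended $\bar\Q$-linearly through $\iota$.

\begin{thmC}
There is a power series $A_\chi$ with coefficients in $H^\times\otimes\bar\Q$ such that $\varphi(\Theta_\chi)+\sL(A_\chi)$ is a $p$-adic modular form, of tame level independent of $\tau$, whenever $\sL$ vanishes on $\cO_H^\times$.
\end{thmC}

The precise statement is Theorem \ref{t:C}. The main obstacle to proving it is that variation of the weight only produces $\log\sigma(x\bar x)$. The other half, $\log\sigma(x/\bar x)$, should come from an anticyclotomic character of $E$, and the units of $E$ obstruct its existence. The character does exist modulo $p^n$ if it may ramify at auxiliary primes. (For the link between such primes and weight one forms, see \cite{DHRV}.) Patching shows that the resulting deformations are modular, with no appeal to Leopoldt's conjecture. The auxiliary primes are then removed by a version of the Kudla--Millson theorem for homology classes modulo $p^n$.

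The series $\Theta(\Phi)$ is defined in \S\ref{s:theta}. It is related to special values in \S\ref{s:values}, where Theorems A and B are deduced from Theorem C. The deformations are constructed in \S\ref{s:def}, and their diagonal restrictions are computed in \S\ref{s:diag}.

\section{Logarithmic theta series}\label{s:theta}

\subsection{Conventions}\label{ss:conv}
Let $K_1(M)$ denote the adelic closure of $\Gamma_1(M)$. It acts on Schwartz functions by the Weil representation. After rescaling the vectors in \eqref{eq:KM}, one may assume that $Q$ is integral on the support of each $\Phi_i$. Choose $N\geq5$ prime to $p$ such that the $\Phi_i$ are fixed by $K_1(N)$ and by the unit scalars congruent to $1$ modulo $N$. Choose a prime $\ell\equiv1\pmod N$, $\ell\ne p$, at which $V$ is split, and at which $K^p$ and the $\Phi_i$ have as factors the stabiliser and the characteristic function of a self-dual lattice $\Lambda_\ell$. The \emph{level} is the triple $(K^p,N,\ell)$.

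From now on $\tau$ is unramified and $E$ has a real place. Since $\tau\in X_p$, the torus is anisotropic over $\Q_p$. Since $V\otimes\Q_p$ is split, it decomposes under the torus as two copies of $\Q_{p^2}$. After multiplying $Q$ by a power of $p$, which does not affect the level, there is a self-dual lattice $\Lambda_p=\Z_{p^2}\oplus\Z_{p^2}$, and $a$ may be taken to be a unit at $p$. The prime $p$ splits completely in $F$, and the primes above it are inert in $E$. Let $\fp_1$ be the one induced by $\sigma$, and $\fp_2$ the other one if $\tau$ is big. Rescaling vectors by powers of $p$, assume that $\ord_pm_i\in\{0,1\}$. Shrinking $U$, assume that $U=U_1\times U_2$ acts factorwise on $V_1\oplus V_2$, with positive real eigenvalues.

Let $\cG$ be the stabiliser of $\Lambda_p$ in $G(\Q)$. By strong approximation it is dense in $G(\Z_p)\times G(\A^{p\infty})$. A \emph{smooth module} will mean a smooth module for $\hat\cG=G(\Z_p)\times G(\A^{p\ell\infty})$.

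\subsection{Hecke operators}
Let $\cL$ be the set of self-dual lattices in $V\otimes\Q_\ell\simeq M_2(\Q_\ell)$. These have the form $\Lambda=\Hom(L_2,L_1)$, for lattices $L_1,L_2\subset\Q_\ell^2$ of equal volume. Let $T_j\Lambda$ be the formal sum of the $n_\ell=\ell^2+\ell+1$ lattices obtained by replacing $L_j$ with a sublattice of index $\ell^2$ in $\ell^{-1}L_j$. The operators $T_1,T_2$ on $\Z[\cL]$ commute with each other and with $\SO(V\otimes\Q_\ell)$. By Shapiro's lemma they induce the usual Hecke operators on the homology and cohomology of congruence groups of level prime to $\ell$.

\begin{lemma}\label{l:eichler}
For $j=1,2$, the sum of the characteristic functions of the lattices in $T_j\Lambda$ is
\[
1_{\ell^{-1}\Lambda}\,1_{Q\in\Z_\ell}+\ell\,1_{\Lambda}\,1_{Q\in\ell\Z_\ell}+\ell^2\,1_{\ell\Lambda}.
\]
\end{lemma}

\begin{proof}
This is Eichler's commutation relation. A vector in one of these lattices lies in $\ell^{-1}\Lambda$ and has integral norm. By the theory of elementary divisors, such a vector $v$ lies in $\ell^2+\ell+1$ of them if $v\in\ell\Lambda$, in $\ell+1$ of them if $v\in\Lambda-\ell\Lambda$ and $\ell\mid Q(v)$, and in exactly one otherwise.
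\end{proof}

Put $\bh_0=(T_1-n_\ell)(T_2-n_\ell)$ and $\bh=\bh_0^2$.

\begin{lemma}\label{l:kill}
For every smooth module $B$ and every $i<s$, the operator $\bh$ annihilates $\rH_i(\cG,\Z[\cL]\otimes B)$.
\end{lemma}

\begin{proof}
First let $B=\Z[\hat\cG/K]$ with $K$ compact and open, and take $K$ to be a product when $G$ is one. The homology is then the sum of the groups $\rH_i(\Gamma',\Z)$ for two arithmetic congruence groups $\Gamma'$, one for each $G(\Q_\ell)$-orbit in $\cL$. On $\rH_0$ both $T_j$ act by $n_\ell$.

Suppose that $s=2$ and $i=1$. If $\Gamma'=\Gamma'_1\times\Gamma'_2$, then $\rH_1(\Gamma')=\rH_1(\Gamma_1')\oplus\rH_1(\Gamma_2')$, and on each summand one of the $T_j$ acts by $n_\ell$. Otherwise $G$ is $\SL_2$ over a real quadratic field, and every subgroup of finite index in $\Gamma'$ is a congruence subgroup \cite{Se}. As $\SL_2(\Z_\ell)$ is perfect, $\rH_1(\Gamma')$ then injects into $K^{\rm ab}$. This injection factors through the degree map $\Z[\cL]\to\Z$, so the $T_j$ again act by $n_\ell$. In all cases $\bh_0$ kills the homology.

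A general $B$ is the quotient of a direct sum $B_0$ of such modules by a smooth submodule $B_1$. Hence $\bh_0$ kills $\rH_0$ for all smooth modules. The exact sequence relating $\rH_1$ for $B_0$, $\rH_1$ for $B$ and $\rH_0$ for $B_1$ gives the rest.
\end{proof}

This is the only use of the extra hypothesis on $V$ in signature $(2,2)$.

\subsection{Theta series of homology classes}
Let $V_+$ be the set of $v\in V$ for which $Q(v)$ is a positive element of $\Z[1/\ell]$. For a ring $A$, let $\cF'(A)$ be the module of functions $V_+\to A$ supported in a finitely generated $\Z[1/\ell]$-module. For $M$ prime to $p\ell$, let $\cS'_M$ be the smooth module of $\Z$-valued Schwartz functions on $V\otimes\A^{p\ell\infty}$ fixed by $K_1(M)$. Multiplication by $1_{\Lambda_p}$ and restriction to $V_+$ embed $\cS'_M\otimes A$ in $\cF'(A)$. Put
\[
\cS_M(A)=\Z[\cL]\otimes\cS'_M\otimes A\ \subset\ \cF(A)=\Z[\cL]\otimes\cF'(A).
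\]
The functions $t\Phi_i$ are viewed as elements of $\cS_N(\Z)$. The rule
\[
\theta(\mathsf c\otimes\Lambda\otimes f)=\sum_{v\in V_+\cap\Lambda}(\mathsf c\cdot\Delta_v)f(v)\,q^{Q(v)}
\]
has finite sums as coefficients, and defines a map $\theta:\rH_s(\cG,\cF(A))\to A[[q]]$. Write $S_2(M,A)=S_2(\Gamma_1(M),\Z)\otimes A$.

\begin{lemma}\label{l:KM}
For every ring $A$, the map $\theta\circ\bh^2$ sends $\rH_s(\cG,\cS_M(A))$ into $S_2(M,A)$.
\end{lemma}

\begin{proof}
Write $\cS'_M\otimes A$ as a quotient of a sum of modules $\Z[\hat\cG/K]$ whose generators map to pure tensors. Apply Lemma \ref{l:kill} to the kernel. It shows that the image of $\bh$ consists of $A$-linear combinations of classes $c\otimes\Phi$, where $\Phi=\Lambda\otimes\Phi'\in\cS_M(\Z)$ is fixed by an arithmetic group $\Gamma'$ and $c\in\rH_s(\Gamma',\Z)$.

By the theorem of Kudla and Millson \cite[Theorem 2]{KM}, $\theta(c\otimes\Phi)$ is the non-constant part of a holomorphic modular form of weight two on $\Gamma_1(M)$. Its constant term at each cusp is a multiple of the integral over $c$ of the Euler form, which is $G(\R)$-invariant (and zero if $s=1$). Since $\bh$ has degree zero, that integral vanishes for $\bh c$.
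\end{proof}

Let $z\in\rH_s(\cG,\cF(A)/\cS_M(A))$. By Lemma \ref{l:kill}, the class $\bh z$ lifts to some $\tilde z\in\rH_s(\cG,\cF(A))$. By Lemma \ref{l:KM},
\[
\theta^\natural(z):=\theta(\bh^2\tilde z)\in A[[q]]/S_2(M,A)
\]
does not depend on the lift. It is compatible with change of $A$, and with replacing $M$ by a multiple.

\subsection{The series attached to a special point}\label{ss:Theta}
Call $\Phi\in\cS_M(\Z)$ \emph{admissible} if it is fixed by $U$ and its components in $\cS'_M$ vanish on $V_2\cap V_+$. The element $\Phi\cdot\log\langle\,\cdot\,,\tilde\tau\rangle$ of $\cF(\Z_{p^2})$ is then well defined. It is fixed by $U$ modulo $\cS_M(\Z_{p^2})$, because $\tilde\tau$ is an eigenvector of $U$. Put
\[
\theta_0(\Phi)=\theta([U]\otimes\bh^3\Phi),\qquad
\Theta(\Phi)=\theta^\natural\bigl([U]\otimes\Phi\log\langle\,\cdot\,,\tilde\tau\rangle\bigr).
\]
For $\gamma\in E^1$, let $\sgn(\gamma)$ be the product of its signs at the real places of $F$ that split in $E$. A character of $C$ is odd precisely when it restricts to $\sgn$ on $E^1$.

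\begin{lemma}\label{l:Theta}
\textup{(1)} For $\gamma\in E^1$ one has $\Theta(\gamma\Phi)=\sgn(\gamma)\Theta(\Phi)$, and likewise for $\theta_0$.

\textup{(2)} Let $A$ be a $\Z_p$-algebra and $\varphi:\Z_{p^2}\to A$ a linear map. Let $\Phi$ be an $A$-linear combination of admissible elements, and let $\Phi'\in\cS_M(A)$. If $f=\Phi\lg\langle\,\cdot\,,\tilde\tau\rangle+\Phi'$ is fixed by $U$, then $\theta([U]\otimes\bh^3f)\equiv\varphi(\Theta(\Phi))$ modulo $S_2(M,A)$.
\end{lemma}

\begin{proof}
The element $\gamma$ normalises $\cG$, centralises $U$ and commutes with $\bh$. It changes $\log\langle\,\cdot\,,\tilde\tau\rangle$ by a constant. It multiplies the orientation of negative $s$-planes, and hence all intersection numbers, by $\sgn(\gamma)$. This gives (1). For (2), use $[U]\otimes\bh f$ as the lift.
\end{proof}

The torus splits $V\otimes\R$ into two planes, of which $s$ are indefinite. On an indefinite plane, let $\sgn$ be $\pm1$ on the two components of the set $Q>0$, and $0$ elsewhere. Let $\sgn(v)$ be the product over the indefinite planes. Let $f\in\cF(A)$ be fixed by $U$ and vanish on $V_2$, and view it as a function by replacing each $\Lambda$ with $1_\Lambda$. For a suitable choice of the signs,
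\begin{equation}\label{eq:torus}
\theta([U]\otimes f)=\sum_{v\in U\backslash V_+}\sgn(v)f(v)\,q^{Q(v)}.
\end{equation}
Indeed, $[U]$ is represented by the quotient by $U$ of the flat in $X_\infty$ formed by the sums of negative lines in the indefinite planes. If no indefinite component of $v$ is zero, then $\Delta_v$ meets this flat exactly when $\sgn(v)\ne0$, and it does so in one point, transversally, with that sign. The remaining case is that of $v\in V_1$ with $V_2$ indefinite. One of the two equations of $\Delta_v$ then vanishes on the flat. Perturbing it by a constant shows that $v$ contributes zero.

\begin{remark}\label{r:small}
For small points a variant is needed. Restrict all functions to the vectors with $Q(v)\in\cR$, replace $\cS'_M$ by its image, and discard the exponents outside $\cR$. Lemma \ref{l:KM} holds with the same proof. The series $\Theta(\Phi)$ is then defined, at exponents in $\cR$, for every $U$-invariant $\Phi$. It satisfies Lemma \ref{l:Theta}(1), and agrees with the previous definition when $\Phi$ is admissible.
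\end{remark}

\section{A limit formula for special values}\label{s:values}

This section expresses the values of $\bt J$ in terms of $\Theta$, and deduces Theorems A and B from Theorem C.

\subsection{$p$-adic modular forms}
Let $\cO$ be the ring of integers of a large finite extension of $\Q_p$. For $M\geq5$ prime to $p$, let $\VV(M)\subset\cO[[q]]$ be the closure of the set of integral $q$-expansions of cusp forms of a given weight $k\geq2$ on the groups $\Gamma_1(Mp^j)$. The following facts are due to Katz and Hida \cite{Ka,Hi86,Hi88}. The module $\VV(M)$ is independent of $k$. Its reduction modulo $p^n$ is the module of cuspidal functions on the Igusa tower, and embeds in $(\cO/p^n)[[q]]$. It carries the weight action $d\mapsto\langle d\rangle$ of $\Z_p^\times$ and the projector $e^{\rm ord}=\lim U_p^{n!}$. The ordinary elements of weight $d\mapsto d^2$ are classical forms on $\Gamma_1(M)\cap\Gamma_0(p)$.

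On forms of tame level $N$ and weight $\kappa$, the operator $T=\ell^2\langle\ell\rangle^{-1}T(\ell^2)$ is given by
\begin{equation}\label{eq:T}
a_m(Tf)=\ell^2\kappa(\ell)^{-1}a_{m\ell^2}(f)+\ell\,1_{\ell\mid m}\,a_m(f)+\kappa(\ell)\,a_{m/\ell^2}(f).
\end{equation}
For an arbitrary power series, write $T_\kappa$ for the operator defined by this formula, and simply $T$ if $\kappa(d)=d^2$. Let $P\in\Z[X]$ be a monic polynomial such that $P(T)$ kills $S_2(\Gamma_1(N)\cap\Gamma_0(p))$. Throughout, $\eps^2=0$.

\begin{lemma}\label{l:ord}
If $Y\in\VV(N)[\eps]$ has weight $\kappa$, with $\kappa(d)\equiv d^2$ modulo $\eps$, then $a_{mp^n}(P(T_\kappa)^2Y)\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
The form $e^{\rm ord}P(T_\kappa)Y$ vanishes modulo $\eps$. It is therefore $\eps$ times an ordinary form of weight two, and is killed by $P(T_\kappa)$.
\end{proof}

\begin{lemma}\label{l:level}
Let $M,M'$ be prime to each other and to $Np$. A series in $(\cO/p^n)[[q]]$ that lies in the reductions of both $\VV(NM)$ and $\VV(NM')$ lies in the reduction of $\VV(N)$.
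\end{lemma}

\begin{proof}
After an unramified extension of scalars, pull both functions back to a component of the Igusa tower with full level $MM'$ structure. They agree by the $q$-expansion principle. One is fixed by $\SL_2(\Z/M')$ and the other by $\SL_2(\Z/M)$, so the common function descends to level $N$.
\end{proof}

\subsection{Annular residues}
Identify $\Lambda_p$ with $M_2(\Z_p)$. This fixes a base vertex in each of the two Bruhat--Tits trees. Let $X^0=\cH^0\times\cH^0\subset X_p$ be the affinoid above this pair of vertices. It contains $\tau$, because both components of a primitive isotropic vector of $\Z_{p^2}\oplus\Z_{p^2}$ are units.

The divisor $D_v$ is the graph of a M\"obius transformation defined over $\Q_p$. It moves the base vertex a distance $j(v)=\ord_pQ(v_0)$, where $v_0\in\Lambda_p$ is a primitive multiple of $v$. In particular $D_v$ misses the preimage of any open edge of the product of the trees, which is the product of an annulus with a connected affinoid. Hence each $f\in\cM_\cR^\times$ has a residue $\res_e(d\log f)\in\Z$ along each oriented edge $e$. This is the analogue of the residue map of \cite[\S2.1]{DPV}.

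Let $\tilde\cM$ be the group of homogeneous functions on the cone over $X_p$ generated by $\cM_\cR^\times$ and the linear forms $\langle v,\cdot\,\rangle$ with $Q(v)\in\cR$. For $k\geq1$, let $\mathcal D_k$ be the set of those $D_v$ with $Q(v)\in\cR$ and $j(v)\leq2k+1$. Let $\mathcal E_k$ be the set of edges that lead from distance $2k+1$ to distance $2k+2$ in one tree, and lie over the base vertex of the other. Each $e\in\mathcal E_k$ bounds an outer disc. Extend $\res_e$ to $\tilde\cM$ by dehomogenising with a linear form that has no zero on that disc or on the annulus of $e$. Orient it so that it counts the zeros of a polynomial in the disc. Divisors and residues define a $\cG$-equivariant map
\[
\Psi_k:\tilde\cM\longrightarrow\Z[\mathcal D_k]\oplus\Z[\mathcal E_k].
\]

\begin{lemma}\label{l:res}
If $D_v\in\mathcal D_k$, then $\Psi_k(\langle v,\cdot\,\rangle)=(D_v,0)$. The cokernel of $\Psi_k$ is the trivial module $\Z$. If $\Psi_k(f)=0$, then $f$ has degree zero and $\log f$ is constant modulo $p^k$ on $X^0$.
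\end{lemma}

\begin{proof}
Fix one variable in $\cH^0$. In the other variable, $\langle v,\cdot\,\rangle$ has a single zero, which lies at distance $j(v)$ from the base vertex. This gives the first assertion.

By the residue theorem, $\deg f$ is the degree of the $\mathcal D_k$-part of its divisor plus the sum of its residues in either one of the trees. So the two sums of residues are equal. There is no other constraint on the image, since the linear forms attached to isotropic vectors of $V\otimes\Q_p$ realise every pair consisting of one edge in each tree.

If $\Psi_k(f)=0$, it follows that $\deg f=0$. Moreover, with one variable fixed in $\cH^0$, the function $f$ has the form $c(1+g)$ with $|g|<1$ on the complement of finitely many open discs of radius $p^{-2k-1}$ with rational centres. The Mittag-Leffler expansion shows that $g$ is constant modulo $p^{2k+1}$ on $\cH^0$.
\end{proof}

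\subsection{The limit formula}
The group $\Gamma$ has finitely many orbits of vertices and edges in the product of the trees, and their stabilisers are arithmetic groups. The $s$-th integral homology and cohomology of these stabilisers is finitely generated, so it is killed by a monic polynomial $\mathbf f$ in $T_1$. The groups $G(\Q)\cap gK^pg^{-1}$, for $g\in\SO(V)(\A^{p\infty})$, fall into finitely many $\SO(V)(\Q)$-conjugacy classes. Choose $\mathbf f$ to work for all of them, and put
\[
\mathbf r=\bh\,\mathbf f^2P(T_1)^2,\qquad \bt=\mathbf r\,\bh^3 .
\]
These operators depend only on the level. Let $R(X)$ be the polynomial obtained from $\mathbf r$ by setting $T_1=T_2=X$. For $\Phi\in\cS_N(\Z)$, let $\Theta_R(\Phi)\in\Z_{p^2}[[q]]$ be the coefficient of $\eps$ in
\[
R(T_\kappa)\bigl(\theta_0(\Phi)+\eps\,\Theta(\Phi)\bigr),\qquad\kappa(d)=d^2(1+\eps\log d).
\]
It is independent of the representative of $\Theta(\Phi)$, because $P$ divides $R$. At small points the next statement uses Remark \ref{r:small}.

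\begin{proposition}\label{p:limit}
If $J_t$ has divisor $t\sD$ and is regular at $\tau$, then
\[
\log\,(\bt J_t)[\tau]=\lim_{n\to\infty}\sum_i a_{m_ip^{n!}}\bigl(\Theta_R(t\Phi_i)\bigr).
\]
\end{proposition}

\begin{proof}
By the choice of $\mathbf f$ it suffices to treat $t=1$. Put $J=J_1$ and $\Gamma_\circ=\Gamma\cap\cG$. Let $\mathcal X\subset X^0$ be the orbit of $\tau$ under the group obtained from $\Gamma_\circ$ by dropping the condition at $\ell$. Let $\cN$ be the $\Q_{p^2}$-vector space generated by a symbol $\mathbf 1$ and by symbols $[z]$, for vectors $z\in V\otimes\Q_{p^2}$ spanning a point of $\mathcal X$, subject to $[cz]=[z]+(\log c)\mathbf 1$. It is an extension of $\Q_{p^2}[\mathcal X]$ by $\Q_{p^2}$. It pairs with $\tilde\cM$ by
\[
(f,[z])=\log f(z),\qquad (f,\mathbf 1)=\deg f .
\]
Let $[\tau]\in\rH_s(\Gamma_\circ,\Z[\mathcal X])$ be the image of $[U]$. By Lemma \ref{l:kill}, the class $\bh[\tau]$ lifts to some $y\in\rH_s(\Gamma_\circ,\cN)$. Then $\log\,(\bt J)[\tau]=(J,\mathbf r\bh^2y)$.

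Let $2k=n!$, with $n$ so large that the $\Phi_i$ are invariant under scaling by $p^k$. The finite products
\[
J^{(k)}(\mathsf c)=\prod_i\ \prod_{v\in V\cap\Lambda_p,\ Q(v)=m_ip^{2k}}\langle v,\cdot\,\rangle^{\Phi_i(v)(\mathsf c\cdot\Delta_v)}
\]
define a class in $\rH^s(\Gamma_\circ,\tilde\cM)$. Let $\Phi_i'$ be the component of $\Phi_i$ in $\cS'_N$. Map $\cN$ to $\cF'(\Q_{p^2}[\eps])$ by
\[
[z]\mapsto\Phi'_i\cdot(1+\eps\log\langle\,\cdot\,,z\rangle),\qquad\mathbf 1\mapsto\eps\Phi'_i .
\]
The $\eps$-part of the image of $y$ is a lift of the kind used to define $\Theta(\Phi_i)$. So the theta series of $\bh^2y$ is $\theta_0(\Phi_i)+\eps\Theta(\Phi_i)$. All functions in the image of $\cN$ satisfy $f(\ell v)=(1+\eps\log\ell)f(v)$. Comparing Lemma \ref{l:eichler} with \eqref{eq:T}, one sees that $T_1$ and $T_2$ both act on their theta series by $T_\kappa$. Hence
\[
(J^{(k)},\mathbf r\bh^2y)=\sum_ia_{m_ip^{2k}}(\Theta_R(\Phi_i)).
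\]

It remains to show that $(J/J^{(k)},\mathbf r\bh^2y)\equiv0$ modulo $p^k$. The first component of the class $\Psi_k(J/J^{(k)})$ vanishes, since the vectors in $J^{(k)}$ account for exactly the terms of \eqref{eq:KM} with $j(v)\leq2k+1$. By Lemma \ref{l:res}, the second component is a restriction of the residue class of $J$. That class lies in the $s$-th cohomology of $\Gamma$ with values in the $\Z$-valued functions on oriented edges, which $\mathbf f$ kills by Shapiro's lemma. Since $\bh$ kills $\rH^{s-1}(\Gamma_\circ,\Z)$, the class $\bh\mathbf f(J/J^{(k)})$ comes from $\rH^s(\Gamma_\circ,\ker\Psi_k)$.

By Lemma \ref{l:res} again, its pairing with $\mathbf fP(T_1)^2\bh^2y$ depends, modulo $p^k$, only on the image of $\mathbf fP(T_1)^2\bh^3[\tau]$ in $\rH_s(\Gamma_\circ,\Z)$. This image is zero by the choice of $\mathbf f$.
\end{proof}

\subsection{Deduction of Theorems A and B}
Here is the precise form of Theorem C. It is proved in \S\ref{s:diag}.

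\begin{theorem}\label{t:C}
Let $\Phi\in\cS_N(\Z)$ be admissible and fixed by $K_E$, and let $\chi$ be an odd character of $C$. Put
\[
\theta_\chi=\sum_{t\in C}\chi(t)^{-1}\theta_0(t\Phi),\qquad\Theta_\chi=\sum_{t\in C}\chi(t)^{-1}\Theta(t\Phi).
\]
There is a series $A_\chi\in(H^\times\otimes\bar\Q)[[q]]$, whose coefficients are units above the primes that split in $E/F$, with the following properties.
\begin{enumerate}
\item For each $m$, the coefficient $a_{mp^{n!}}(P(T)A_\chi)$ is independent of $n\gg0$.
\item For each pair $(\iota,\varphi)$ with $\sL(\cO_H^\times)=0$, the series $\theta_\chi+\eps(\varphi(\Theta_\chi)+\sL(A_\chi))$ lies in $\VV(N)[1/p][\eps]$ and has weight $d\mapsto d^2(1+\eps\lg d)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems A and B]
By compactness, there is a sequence of integers $n$ along which the right hand side of Proposition \ref{p:limit} converges for every $t\in C$. By Lemma \ref{l:Theta}(1) the limit is an odd function $\Omega:C\to\Q_{p^2}$.

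If $\tau$ is big, the $\Phi_i$ are admissible. If it is small, use weak approximation to choose $\gamma\in E^1$ with $\sgn(\gamma)=-1$ and $\gamma\Lambda_\ell=\Lambda_\ell$. Then $\Phi_i-\gamma\Phi_i$ is admissible, and using it in place of $\Phi_i$ doubles $\Omega$, by Remark \ref{r:small}. So Theorem \ref{t:C} applies in both cases. Together with Lemma \ref{l:ord}, it gives elements $\alpha_\chi\in H^\times\otimes\bar\Q$, independent of $(\iota,\varphi)$, such that
\begin{equation}\label{eq:chi}
\sum_{t\in C}\chi(t)^{-1}\varphi(\Omega(t))=\sL(\alpha_\chi)\qquad\text{whenever }\sL(\cO_H^\times)=0 .
\end{equation}

For $y\in H^\times$, let $\mathrm{reg}(y)$ be the function $t\mapsto\log\sigma(\rec(t)^{-1}y)$. Then $\sL(y)=\sum_t\chi(t)^{-1}\varphi(\mathrm{reg}(y)(t))$. Let $\mathcal W$ be the quotient of the space of functions $C\to\Q_{p^2}$ by the $\Q_p$-span of $\mathrm{reg}(\cO_H^\times)$. Let $\alpha'$ be the sum, over the odd $\chi$, of the projections $|C|^{-1}\sum_g\chi(g)\rec(g)\alpha_\chi$.

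By duality, \eqref{eq:chi} says that $\Omega-\mathrm{reg}(\alpha')\in\mathcal W\otimes_\Q\bar\Q$ maps to zero in $\mathcal W\otimes_{\Q_p}\bar\Q_p$ for every $\iota$. It is therefore zero. Apply a $\Q$-linear retraction $\bar\Q\to\Q$ and project to the odd part. This gives $\Omega=\mathrm{reg}(\alpha u)$ with $\alpha$ and $u$ as required, and Theorem B follows from Proposition \ref{p:limit}.

If $E$ is totally real, the odd part of $\cO_H^\times\otimes\Q$ is zero by Dirichlet's theorem, so $u=1$. The kernel of $\log$ consists of the elements with a non-zero power in $p^\Z$. Hence a non-zero power of $(\bt J)[\tau]$ lies in $\sigma(H^\times)$, which proves Theorem A.
\end{proof}

\section{Deformations of weight one theta series}\label{s:def}

Fix an odd character $\chi$, viewed as a character of the adelic norm one torus, and a pair $(\iota,\varphi)$ with $\sL(\cO_H^\times)=0$. Characters of Galois groups are identified with id\`ele class characters. Let $\eta$ be the quadratic character of $E/F$, and put $d_F=[F:\Q]$.

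\subsection{The weight one form}
By Tate's theorem on lifting projective representations, $\chi$ extends to a Hecke character $\psi$ of $E$ of finite order. Above $p$ the character $\psi$ factors through the norm. After twisting by a character of $F$, one may assume that $\psi$ is trivial at the places above $p$.

Put $\rho=\mathrm{Ind}_E^F\psi$, in a basis where $G_E$ acts by $\mathrm{diag}(\psi,\psi^c)$. Then $\psi/\psi^c=\chi\circ\rec^{-1}$. Since $\chi$ is odd and $E$ has a real place, $\rho$ is irreducible and totally odd. It therefore comes from a Hilbert cusp form of weight one. It is unramified above $p$, with Frobenius eigenvalues $\pm1$.

As $p$ is odd, $\chi$ is non-trivial modulo $p$. So $\bar\rho$ is absolutely irreducible, with dihedral projective image of order prime to $p$. It remains so over $F(\zeta_p)$, which is totally ramified above $p$. Thus $\bar\rho$ is $p$-distinguished and satisfies the Taylor--Wiles hypothesis.

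Let $S$ be the set of places of $F$ above a finite set of rational primes. Choose this set to contain the divisors of $Np\ell$, and so large that outside it $E/\Q$ and $\psi$ are unramified, $a$ is a unit, and $\Phi$ is the characteristic function of the sum of $\cO_E$ and a self-dual lattice of $V_2$.

\subsection{Modularity of first order deformations}
Let $\Sigma$ be a finite set of primes $\fq\notin S$ with $\mathrm N\fq\equiv1\pmod p$, at which $\bar\rho(\mathrm{Frob}_\fq)$ has distinct eigenvalues. Choose a sign $e_j$ for each $\fp_j$. Let $R_\Sigma$ be the universal ring for the deformations of $\bar\rho$ that
\begin{itemize}
\item have determinant $\det\rho$ and are unramified outside $S\cup\Sigma$;
\item have at each $\fp_j$ a quotient character $\delta_j$ lifting $y\mapsto e_j^{\ord(y)}$.
\end{itemize}
Let $x:R_\Sigma\to\cO$ be the point given by $\rho$.

Fix a sufficiently small level at the places of $S$ prime to $p$, and the usual Taylor--Wiles level at $\Sigma$. Consider the nearly ordinary cusp forms of parallel weight two with this tame level. A point of $R_\Sigma$ is \emph{classical} if it is the twist of the Galois representation of such a form by the inverse square root of the pro-$p$ part of the cyclotomic character. Let $\cT_\Sigma$ be the image of $R_\Sigma$ under all classical points. This is a local component of Hida's Hecke algebra \cite{Hi89} with fixed central character. The $p$-stabilisations of the weight one form belong to Hida families \cite[Theorem 3]{Wi}, so $x$ factors through $\cT_\emptyset$.

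\begin{proposition}\label{p:TW}
There are an integer $c\geq0$ and sets $\Sigma_r$ as above, for $r\geq1$, with $\mathrm N\fq\equiv1\pmod{p^r}$ for all $\fq\in\Sigma_r$, such that the following hold for every choice of signs.
\begin{enumerate}
\item The group $\rH^1(G_{F,S},\ad^0\bar\rho(1))$ injects into $\bigoplus_{\fq\in\Sigma_r}\rH^1(F_\fq,\ad^0\bar\rho(1))$.
\item If $r$ is large in terms of $n$, and $x+\eps\partial:R_{\Sigma_r}\to(\cO/p^n)[\eps]$ is an $\cO$-algebra homomorphism, then $p^c\partial$ factors through $\cT_{\Sigma_r}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The input is the Taylor--Wiles--Kisin construction \cite{TW}, \cite[\S3]{Ki}, applied to Hida families as in \cite[Ch.~3]{Hi06} and \cite{Ge}. Let $M_\Sigma$ be the localised nearly ordinary homology of the modular curves if $F=\Q$, and of the totally definite quaternion algebra of discriminant one otherwise. It is a faithful $\cT_\Sigma$-module. A superscript $\square$ denotes framing at $S$. The construction provides sets $\Sigma_r$ of a fixed size $b$ satisfying (1), and the following objects.
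\begin{itemize}
\item A ring $R_\infty$, with maximal ideal $\mathfrak m$, of power series in $b+|S|-1-d_F$ variables over the completed tensor product of the local lifting rings at $S$ (with fixed determinant, and nearly ordinary above $p$).
\item Surjections $R_\infty\to R^\square_{\Sigma_r}$ under which the point $x$, with its standard framing, pulls back to a sequence $x_r$ converging to a point $x_\infty$.
\item An $R_\infty$-module $M_\infty$ with quotient $M_\emptyset$, such that $M_\infty/\mathfrak m^k\simeq M_{\Sigma_r}^\square/\mathfrak m^k$ for $r\geq k$. It is finite and free over a power series ring over $\cO$ in $D=d_F+b+4|S|-1$ variables, which acts through $R_\infty$.
\end{itemize}
After passing to a subsequence, the same sets serve for all choices of signs.

Since $\rho$ has finite image, $\rH^2(F_v,\ad^0\rho)=0$ in characteristic zero for $v\nmid p$. So the generic fibre of the lifting ring at $v$ is smooth of dimension $3$ at $\rho$. At $\fp_j$ the lifting ring is formally smooth of relative dimension $5$, because $F_{\fp_j}=\Q_p$ and the residual characters are distinct and unramified. The localisation of $R_\infty$ at $x_\infty$ is therefore regular, of dimension
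\[
3|S|+2d_F+(b+|S|-1-d_F)=D.
\]
The localisation of $M_\infty$ there is non-zero and has depth at least $D$, so it is free. Consequently there are $R_\infty$-linear maps $R_\infty\to M_\infty\to R_\infty$ whose composite is multiplication by an element $f$ with $x_\infty(f)\neq0$. Choose $c$ with $p^c\in x_\infty(f)\cO$.

Given $n$, choose $k$ so that $\mathfrak m^k$ is killed by every local homomorphism to $(\cO/p^n)[\eps]$, and let $r\geq k$. Let $z\in R_{\Sigma_r}$ map to zero in $\cT_{\Sigma_r}$, and lift it to $\tilde z\in R_\infty$. Then $\tilde z$ kills $M_\infty/\mathfrak m^k$, so $f\tilde z\in\mathfrak m^k$. Apply $x+\eps\partial$. Since $x(z)=0$, this gives $x_r(f)\partial(z)=0$. For large $r$, the elements $x_r(f)$ and $x_\infty(f)$ have the same valuation, and (2) follows.
\end{proof}

\subsection{An explicit deformation}
Call a finite place $v$ of $F$ \emph{active} if it does not split in $E$ and $\chi_v=1$. At such a place $\rho|_{G_v}=\mu_v\oplus\mu_v\eta$ for some character $\mu_v$. The $\fp_j$ are active, with $\mu_{\fp_j}=1$, and so are the inert places outside $S$. The map $\varphi$ may be multiplied by a power of $p$. This is done once, so that $\varphi(\Z_{p^2})\subset\cO$ and the cocycle $\xi$ below is integral.

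\begin{proposition}\label{p:def}
For each active $v$ there is an element $b_v\in H^\times\otimes\bar\Q$, a unit outside $v$ and independent of $(\iota,\varphi)$, with the following property. For $r\geq n$ there are a character $\tilde\psi=\psi(1+\eps\lambda)$ of $G_E$ with values in $(\cO/p^n)[\eps]$, unramified outside $S\cup\Sigma_r$, and for each choice of signs a point $\tilde\rho$ of $R_{\Sigma_r}$ over $(\cO/p^n)[\eps]$ lifting $x$, such that:
\begin{enumerate}
\item $\lambda(y)=-\frac12\lg(y/\bar y)$ on $E_{\fp_1}^\times$, and $\lambda$ vanishes at every other place that is non-split or lies in $S$;
\item at split places, $\tr\tilde\rho=\tilde\psi+\tilde\psi^c$;
\item at active places $v\nmid p$,
\[
\tr\tilde\rho=\mu_v\bigl(1+\eps e_1\sL(b_v)\ord_v\bigr)+\mu_v\eta\bigl(1-\eps e_1\sL(b_v)\ord_v\bigr);
\]
\item the quotient characters are
\begin{align*}
\delta_1(y)&=e_1^{\ord y}\bigl(1+\tfrac12\eps\lg y+\eps\sL(b_{\fp_1})\ord y\bigr),\\
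\delta_2(y)&=e_2^{\ord y}\bigl(1+\eps e_1e_2\sL(b_{\fp_2})\ord y\bigr).
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\ad^0\rho=\eta\oplus\mathfrak a$, where $\eta$ is spanned by $Z=\mathrm{diag}(1,-1)$ and $\mathfrak a$ consists of the antidiagonal matrices. For active $v$, let $I_v\in\mathfrak a$ be the involution with $\rho(g)=\mu_v(g)I_v$ for $g\in G_v-G_E$. Scale the basis so that $I=I_{\fp_1}=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

\emph{The antidiagonal class.} Let $\mathfrak P$ be the prime of $H$ given by $\sigma$, and $\mathrm{Fr}\in\Gal(H/F)$ its Frobenius. Then $H_{\mathfrak P}=\Q_{p^2}$. The map
\[
y\longmapsto\begin{pmatrix}0&\lg\bar y\\ \lg y&0\end{pmatrix}
\]
on $H_{\mathfrak P}^\times$ extends uniquely to a $\Gal(H/F)$-equivariant homomorphism $\xi_p$ from $(H\otimes_FF_{\fp_1})^\times$ to $\mathfrak a$. For $y\in H^\times$, formula \eqref{eq:L} gives
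\begin{equation}\label{eq:xi}
\xi_p(y)=\begin{pmatrix}0&\sL(\mathrm{Fr}\,y)\\ \sL(y)&0\end{pmatrix}.
\end{equation}
So $\xi_p$ kills $\cO_H^\times$. By class field theory there is a unique homomorphism $G_H\to\mathfrak a$, unramified outside $\fp_1$, that agrees with $\xi_p$ on local units. It is equivariant, and hence extends to a cocycle $\xi:G_F\to\mathfrak a$.

For active $v$, the function $\beta_v=\frac12\tr(\xi I_v)$ is a homomorphism on $G_v$, unramified unless $v=\fp_1$. Let $\varpi$ be a uniformiser of $F_v$, equal to $p$ if $v\mid p$. View it as an id\`ele at the prime of $H$ determined by $G_v$, and let $\pi\in H^\times\otimes\Q$ have the same divisor. By global reciprocity, the value of $\xi$ on this id\`ele is $-\xi_p(\pi)$. Hence $\beta_v(\varpi)$ is a fixed rational multiple of $\tr(\xi_p(\pi)I_v)$. By \eqref{eq:xi}, it equals $\sL(b_v)$ for a fixed $\bar\Q$-linear combination $b_v$ of $\pi$ and $\mathrm{Fr}\,\pi$.

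\emph{The diagonal class.} Put $B=\eta\otimes\cO/p^n$. A class in $\rH^1(G_{F,S\cup\Sigma_r},B(1))$ that is locally trivial at $\Sigma_r$ is zero. Over the residue field this follows from Proposition \ref{p:TW}(1). The general case follows by d\'evissage, because each $G_\fq$ acts on $B(1)$ through $\pm1$. By Poitou--Tate duality, the map
\[
\rH^1(G_{F,S\cup\Sigma_r},B)\longrightarrow\bigoplus_{v\in S}\rH^1(F_v,B)
\]
is surjective. Classes in these groups are the same as anticyclotomic homomorphisms over $E$. So there is a class $\lambda$ satisfying (1) on $S$. It vanishes at the inert places outside $S$, since the unramified cohomology of $B$ is zero there, and since $\rH^1(F_\fq,B)=0$ for inert $\fq\in\Sigma_r$.

\emph{The deformation.} Put $X=\lambda Z+e_1\xi$ and $\tilde\rho=(1+\eps X)\rho$. Taking traces gives (2) and (3). At $\fp_2$ the deformation is unramified. It is therefore a sum of two characters, and the one on which $I_{\fp_2}=e_2$ is the stated $\delta_2$.

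At $\fp_1$, put $\lg^\pm y=\frac12(\lg y\pm\lg\bar y)$. On inertia, viewed through the units of $E_{\fp_1}$,
\[
X=e_1\lg^+\cdot\, I-\lg^-\cdot\, Z(1+e_1I).
\]
This preserves the line on which $I=-e_1$. The obstruction to lifting that line to a $G_{\fp_1}$-stable one lies in $\rH^1(F_{\fp_1},B)$ and vanishes on inertia, so it is zero. The quotient character is $e_1^{\ord}(1+\eps\beta_{\fp_1})$. Finally $\beta_{\fp_1}(y\bar y)=\lg^+y=\frac12\lg(y\bar y)$ for units $y$, which gives (4).
\end{proof}

\section{Diagonal restrictions}\label{s:diag}

This section computes the Fourier expansions of the deformations of Proposition \ref{p:def}, and proves Theorem C. Write $\Sigma=\Sigma_r$. \emph{All identities modulo $p^n$ are understood after multiplication by a fixed power of $p$, independent of $n$ and $r$.}

\subsection{Fourier coefficients in families}
Let $v\nmid p$. Attach to each classical point the Kirillov model of its local component at $v$. Twist it by an unramified character so that, when the local trace is $\mu_1+\mu_2$ and the component is an irreducible principal series, it consists of the functions
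\begin{equation}\label{eq:PS}
W(\phi;\mu_1,\mu_2)(\nu)=\int_{F_v^\times}\phi(\nu y,y^{-1})\,\mu_1(\nu y)\,\mu_2(y^{-1})\,d^\times y .
\end{equation}
Here $\phi$ is a Schwartz function on $F_v^2$, and the local units have volume one. This uses local-global compatibility \cite{Ta}. The map \eqref{eq:PS} is $\SL_2(F_v)$-equivariant for the Weil representation \cite[\S3]{JL}. Likewise, for a Schwartz function $\phi$ on $E_v$, put
\begin{equation}\label{eq:orb}
W_\phi(ax\bar x)=\int_{E_v^1}\phi(tx)\,\psi_v(tx)\,dt ,
\end{equation}
and extend by zero. This is an equivariant map to the Kirillov model attached to $\rho$ \cite[\S4]{JL}.

\begin{lemma}\label{l:local}
Let $v\in S$ be prime to $p$. Let $\mathcal V$ be a finite-dimensional $\SL_2(\cO_{F_v})$-stable space of $\bar\Q$-valued Schwartz functions on $E_v$. There are functions $\bW_\phi:F_v^\times\to R_\Sigma\otimes_\cO\bar\Q_p$, linear in $\phi\in\mathcal V$ and with denominators bounded independently of $\Sigma$, such that:
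\begin{enumerate}
\item at each classical point, $\phi\mapsto\bW_\phi$ is an $\SL_2(\cO_{F_v})$-equivariant map to the Kirillov model;
\item at $\tilde\rho$ one has $\bW_\phi=W_\phi$ if $v$ is not active, and $\bW_\phi=W_\phi+\eps e_1\sL(b_v)W'_\phi$ if it is. Here $W'_\phi$ is $\bar\Q$-valued, invariant under an open group of units, and independent of $\iota,\varphi,n,r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The classical points have bounded conductor and fixed central character at $v$. So only finitely many discrete series occur among their local components. For each one whose trace $\vartheta$ differs from that of $\rho|_{G_v}$, choose $g\in G_v$ with $\vartheta(g)\ne\tr\rho(g)$, and form
\[
1-\left(\frac{\tr\rho^{\rm univ}(g)-\tr\rho(g)}{\vartheta(g)-\tr\rho(g)}\right)^2 .
\]
If $\rho|_{G_v}$ is irreducible, include one more such factor, with $g$ a commutator on which $\rho$ is non-trivial and with $2$ in place of $\vartheta(g)$. It vanishes at all principal series points. The product $\mathbf c$ of these factors equals $1$ at $\tilde\rho$. In the irreducible case, take $\bW_\phi=\mathbf cW_\phi$.

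Suppose that $\rho|_{G_v}=\mu_1^\circ\oplus\mu_2^\circ$. By complete reducibility, there is an equivariant map $\phi\mapsto\phi^\sharp$ over $\bar\Q$ with $W(\phi^\sharp;\mu_1^\circ,\mu_2^\circ)=W_\phi$. If $\mu_1^\circ=\mu_2^\circ$, put $k(\mu)=\frac12$. Otherwise choose $y_0$ with $\mu_1^\circ(y_0)\neq\mu_2^\circ(y_0)$, and let $k(\mu)$ be a polynomial in $\mu(y_0)$ such that $k-1$ vanishes doubly at $\mu_1^\circ$ and $k$ vanishes doubly at $\mu_2^\circ$. Consider
\[
k(\mu_1)\,W(\phi^\sharp;\mu_1,\mu_2)+k(\mu_2)\,W(\phi^\sharp;\mu_2,\mu_1).
\]
For characters of bounded conductor, each value of this function is a finite combination, with bounded denominators, of the expressions
\[
\mu_1(g)\mu_2(g')+\mu_2(g)\mu_1(g')=\tr(g)\tr(g')-\tr(gg').
\]
Substitute the universal trace and multiply by $\mathbf c$. The result satisfies (1). Property (2) follows from Proposition \ref{p:def}(1)--(3), with $W'_\phi$ the derivative of \eqref{eq:PS} in the unramified direction.
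\end{proof}

For $v\notin S\cup\Sigma$, let $\bW_v$ be the spherical function, with $\bW_v(\varpi^k)=\sum_{i=0}^k\mu_1(\varpi)^i\mu_2(\varpi)^{k-i}$. It has values in $R_\Sigma$. If $v$ splits, its value at $\tilde\rho$ is the integral \eqref{eq:orb} of $1_{\cO_{E_v}}$ against $\tilde\psi$. If $v$ is inert, it has the form in Lemma \ref{l:local}(2), with
\begin{equation}\label{eq:good}
W'_v(\nu)=(1+\ord_v\nu)\,\mu_v(\nu)\quad\text{if $\ord_v\nu$ is odd and positive},
\end{equation}
and $W'_v(\nu)=0$ otherwise.

At $\fq\in\Sigma$, the universal representation is a sum of two tame characters $\mu_1,\mu_2$ that are residually distinct. Put
\[
\bW_\fq(\nu)=1_{\cO_\fq}(\nu)\,\frac{\mu_1(\varpi\nu)-\mu_2(\varpi\nu)}{\mu_1(\varpi)-\mu_2(\varpi)}\in R_\Sigma .
\]
It lies in the Kirillov model at each classical point, and it is spherical at unramified points. So inert primes of $\Sigma$ behave at $\tilde\rho$ like the other inert primes.

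Let $\fq$ be split, and let $a_1,a_2$ be the values of $\mu_1(\varpi),\mu_2(\varpi)$ at $x$. The function $1_{\cO_\fq}\mu_1$ arises in \eqref{eq:PS} from $1_{\cO_\fq\times\cO_\fq^\times}(y_1,y_2)\,(\mu_1/\mu_2)(y_2)$, and similarly for $\mu_2$. Hence $\bW_\fq$ at $\tilde\rho$ is the integral \eqref{eq:orb}, against $\tilde\psi$, of a function $\phi^0_\fq+\eps\phi'_\fq$ whose product with $\tilde\psi_\fq$ is invariant under the norm one units. Here
\[
\phi^0_\fq=(a_1-a_2)^{-1}\bigl(a_11_{\cO_\fq\times\cO_\fq^\times}-a_21_{\cO_\fq^\times\times\cO_\fq}\bigr).
\]
The element $t_\fq=(\varpi,\varpi^{-1})$ has $\chi(t_\fq)=a_1/a_2$, so
\begin{equation}\label{eq:coinv}
\phi_\fq^0-1_{\cO_\fq\times\cO_\fq}=\frac{a_2}{a_1-a_2}\,\bigl(t_\fq-\chi(t_\fq)\bigr)1_{\cO_\fq\times\varpi\cO_\fq}.
\end{equation}

\subsection{The derivative of the diagonal restriction}
View $\bh^3\Phi$ as a Schwartz function on $V\otimes\A^{p\infty}$. It is fixed by $K_1(N)$. Suppose first that $\tau$ is big. Apply the tensor product of the maps $\bW$ above to $\bh^3\Phi$, and call the resulting function $\mathbf w$. Let $\nu$ range over the totally positive $p$-integral elements of $F$, with images $\nu_1,\nu_2\in\Z_p$, and put
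\[
\mathbf F=\sum_\nu\mathbf w(\nu)\,\delta_1(\nu_1)\,\delta_2(\nu_2)\,q^{\Tr\nu}.
\]

If $\tau$ is small, write $\bh^3\Phi=\sum_j\phi_j\otimes\phi_j'$ according to $V=V_1\oplus V_2$. Let $g_j$ be Hecke's theta series of weight one attached to $\phi'_j\otimes1_{\Z_{p^2}}$, that is, the sum over $U_2\backslash V_2$ weighted by $\sgn$ if $V_2$ is indefinite. Let $\nu=(\nu_1,\nu_2)$ range over the pairs of $p$-integral rationals with $\nu_1>0$ and $\nu_2\geq0$. Define $\mathbf F$ by the same formula, with
\[
\mathbf w(\nu)=\sum_j\bW_{\phi_j}(\nu_1)\,a_{\nu_2}(g_j),\qquad\Tr\nu=\nu_1+\nu_2,\qquad\delta_2=1 .
\]
Only those $\nu_2$ of even valuation occur, where $\ord0=\infty$ counts as even. Put $b_{\fp_2}=0$ in this case.

At a classical point, $1_{\Z_p}\delta_j$ is the Kirillov function of the nearly ordinary vector at $\fp_j$. The twists made above do not change the coefficients, since an id\`ele class character of Galois type has trivial finite part on totally positive elements. So $\mathbf F$ specialises to the diagonal restriction of a Hilbert cusp form of weight two, or to a sum of products of cusp forms of weight two with the $g_j$.

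By equivariance, this specialisation has level $\Gamma_1(NMp^k)$ for some $k$, where $M$ is a fixed power of the product of the rational primes below $\Sigma$. The two diagonal characters at $\fp_j$ have ratio $\delta_j^2$ on units, so its $p$-adic weight is
\begin{equation}\label{eq:weight}
d\longmapsto d^2\prod_j\delta_j(d)^2 .
\end{equation}

\begin{lemma}\label{l:modular}
If $r$ is large in terms of $n$, the value of $\mathbf F$ at $\tilde\rho$ lies in $(\VV(NM)/p^n)[\eps]$ and has weight $d\mapsto d^2(1+\eps\lg d)$.
\end{lemma}

\begin{proof}
Write $\tilde\rho$ as $x+\eps\partial$. By Proposition \ref{p:TW}, both $x$ and $p^c\partial$ are continuous linear maps $\cT_\Sigma\to\cO/p^n$. Any such map factors through the image of $\cT_\Sigma$ under finitely many classical points, which is a finite free $\cO$-module. It therefore lifts to a linear combination of classical points with values in $\cO$. This proves the first assertion. The second follows by evaluating \eqref{eq:weight} with Proposition \ref{p:def}(4).
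\end{proof}

The local calculations give
\[
\mathbf w(\nu)\big|_{\tilde\rho}=w(\nu)+\eps\,w_\lambda(\nu)+\eps\,e_1\sL(w'(\nu)).
\]
Here $w+\eps w_\lambda$ is obtained from the integrals \eqref{eq:orb} against $\tilde\psi$, with the functions $\phi_\fq^0+\eps\phi'_\fq$ at the split primes of $\Sigma$. The element $w'(\nu)\in H^\times\otimes\bar\Q$ is the finite sum, over the active $v\nmid p$, of $b_v$ times the expression for $w(\nu)$ with $W$ replaced by $W'$ at $v$. The functions $w$ and $w'$ do not depend on $\iota,\varphi,n,r$.

Let $[\mathrm{ee}]$, $[\mathrm{oe}]$ and $[\mathrm{oo}]$ be the indicator functions of the stated parities of $(\ord\nu_1,\ord\nu_2)$. By Proposition \ref{p:def}(4), the average over all signs of the value of $\mathbf F$ at $\tilde\rho$ is
\begin{equation}\label{eq:main}
\sum_\nu[\mathrm{ee}]\,(w+\eps w_\lambda)(\nu)\,\bigl(1+\tfrac12\eps\lg\nu_1\bigr)\,q^{\Tr\nu}\ +\ \eps\,\sL(A),
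\end{equation}
where, in additive notation,
\begin{equation}\label{eq:A}
A=\sum_\nu\Bigl([\mathrm{oe}]\,w'(\nu)+[\mathrm{ee}]\,w(\nu)\ord(\nu_1)\,b_{\fp_1}+[\mathrm{oo}]\,w(\nu)\ord(\nu_2)\,b_{\fp_2}\Bigr)q^{\Tr\nu}.
\end{equation}

\begin{lemma}\label{l:identify}
There is a rational number $c_0\neq0$, independent of $\iota,\varphi,n,r$, such that the first sum in \eqref{eq:main} equals $c_0(\theta_\chi+\eps\varphi(\Theta_\chi))$ modulo $\eps S_2(NM,\cO/p^n)$.
\end{lemma}

\begin{proof}
Let $\tilde\Phi=\Phi^0+\eps\Phi'$ be obtained from $\Phi$ by inserting $\phi_\fq^0+\eps\phi_\fq'$ at the split primes of $\Sigma$. Enlarging the exponents in $M$, one may assume that these functions, and those arising from \eqref{eq:coinv}, lie in $\cS_{NM}$.

By the Hasse norm theorem, only those $\nu$ whose component in $F$ has the form $ax\bar x$, with $x\in E^\times$, contribute. For such $x$, the archimedean part of $\psi(x)$ is $\sgn(x)$, up to a fixed sign. So the product formula and Proposition \ref{p:def}(1) give
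\[
\prod_{v\nmid p\infty}\tilde\psi_v(x)=\pm\sgn(x)\bigl(1+\tfrac12\eps\lg\sigma(x/\bar x)\bigr).
\]
Multiplying by $1+\frac12\eps\lg\nu_1$ turns the last factor into $1+\eps\lg\sigma(x)+\frac12\eps\lg\sigma(a)$.

Break the adelic integral over the torus into cosets of $E^1_+K_E$, and use \eqref{eq:torus}. The sum becomes
\[
c_0\sum_{t\in C}\chi(t)^{-1}\,\theta\Bigl([U]\otimes\bh^3\bigl(t\tilde\Phi\cdot(1+\eps\lg\langle\,\cdot\,,\tilde\tau\rangle+\eps c_t)\bigr)\Bigr).
\]
Here the $c_t$ are constants, and $c_0$ accounts for the sign, the measures and the index of $U_1$ in $E^1_+\cap K_E$. Each function in this expression is fixed by $U$, because $\tilde\Phi\prod_{v\nmid p\infty}\tilde\psi_v$ is fixed by $K_E$.

By Lemma \ref{l:Theta}(2), the terms $\Phi'$ and $c_t$ do not contribute modulo cusp forms. What remains is
\[
c_0\sum_{t\in C}\chi(t)^{-1}\bigl(\theta_0(t\Phi^0)+\eps\,\varphi(\Theta(t\Phi^0))\bigr).
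\]
This expression is linear in $\Phi^0$, and replacing $\Phi^0$ by $t_\fq\Phi^0$ multiplies it by $\chi(t_\fq)$. By \eqref{eq:coinv}, in which $a_1-a_2$ is a unit, $\Phi^0$ may therefore be replaced by $\Phi$.
\end{proof}

\subsection{Proof of Theorem C}
Put $A_\chi=c_0^{-1}A$. It is independent of $(\iota,\varphi)$. Its coefficients are combinations of the $b_v$, so they are units above the split primes.

\begin{proof}[Proof of Theorem \ref{t:C}(2)]
The series $Y=\theta_\chi+\eps(\varphi(\Theta_\chi)+\sL(A_\chi))$ has bounded denominators and does not depend on $n$ or $r$. By Lemmas \ref{l:modular} and \ref{l:identify}, a fixed multiple of $Y$ is congruent modulo $p^n$ to a form of tame level $NM$ and of the required weight, for all large $r$. The primes of $\Sigma_r$ have norm greater than $p^r$, so two suitable values of $r$ give coprime integers $M$. Lemma \ref{l:level} then lowers the tame level to $N$. Now let $n\to\infty$.
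\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}(1)]
Put $o(\nu)=\min(\ord\nu_1,\ord\nu_2)$. In \eqref{eq:A}, write $\ord\nu_j=(\ord\nu_j-o(\nu))+o(\nu)$. This gives $A=A'+A''$, where $A''$ collects the terms with the factor $o(\nu)$.

Only those $\nu$ with $\ord\nu_1\neq\ord\nu_2$ occur in $A'$, and they satisfy $o(\nu)=\ord_p\Tr\nu$. So multiplication by $p^k$ is a bijection from those of trace $m$ to those of trace $mp^k$. The functions $w$ and $w'$ are invariant under this multiplication when $k$ is sufficiently divisible. Hence $a_{mp^{n!}}(A')=a_m(A')$ for all large $n$, and the same holds for $P(T)A'$.

The series $A''$ is a $q$-adically convergent combination of the series $f_k(q^{p^k})$, where
\[
f_k=\sum_\nu[\mathrm{ee}]\,w(p^k\nu)\,q^{\Tr\nu}
\]
and $k$ is even if $\tau$ is small. The indicator function of the $p$-integral elements of even valuation is the spherical Kirillov function of $\rho$ at $\fp_j$. Moreover $\mathrm{diag}(p^k,1)$ normalises $K_1(N)$ away from $p$. So $f_k$ is the diagonal restriction of a classical form of weight one (a sum of products of two such forms if $\tau$ is small), and lies in $S_2(\Gamma_1(N))$. Since $T$ commutes with $q\mapsto q^p$, it follows that $P(T)A''=0$.
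\end{proof}

\begin{remark}
The proof expresses $\alpha$ through finitely many coefficients of $A'$. By \eqref{eq:good}, a prime outside the sets $S$ can divide $\alpha$ only if it lies above an inert prime of $F$ dividing one of the finitely many $\nu$ of trace $m_i\ell^{2j}$, with $|j|\leq\deg R$, that occur in \eqref{eq:A}. This has the shape of the criterion of Bruinier and Yang \cite{BY} for CM values of Borcherds products. A criterion of that kind was observed numerically for Bianchi cocycles in \cite{GGM}.
\end{remark}

\begin{thebibliography}{FLPSW}

\bibitem[BDGR]{BDGR} L.~Beneish, H.~Darmon, L.~Gehrmann, M.~Roset, \emph{The Gross--Kohnen--Zagier theorem via $p$-adic uniformization}, arXiv:2403.18688.

\bibitem[BY]{BY} J.~Bruinier, T.~Yang, \emph{CM-values of Hilbert modular functions}, Invent. Math. 163 (2006).

\bibitem[CL]{CL} P.~Charollois, Y.~Li, \emph{Harmonic Maass forms associated to real quadratic fields}, J. Eur. Math. Soc. 22 (2020).

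\bibitem[Da]{Da} M.~Daas, \emph{CM-values of $p$-adic $\Theta$-functions}, preprint (2023).

\bibitem[DGL]{DGL} H.~Darmon, L.~Gehrmann, M.~Lipnowski, \emph{Rigid meromorphic cocycles for orthogonal groups}, arXiv:2308.14433.

\bibitem[DHRV]{DHRV} H.~Darmon, M.~Harris, V.~Rotger, A.~Venkatesh, \emph{The derived Hecke algebra for dihedral weight one forms}, Michigan Math. J. 72 (2022).

\bibitem[DLR]{DLR} H.~Darmon, A.~Lauder, V.~Rotger, \emph{Overconvergent generalised eigenforms of weight one and class fields of real quadratic fields}, Adv. Math. 283 (2015).

\bibitem[DPV]{DPV} H.~Darmon, A.~Pozzi, J.~Vonk, \emph{The values of the Dedekind--Rademacher cocycle at real multiplication points}, arXiv:2103.02490.

\bibitem[DV]{DV} H.~Darmon, J.~Vonk, \emph{Singular moduli for real quadratic fields: a rigid analytic approach}, Duke Math. J. 170 (2021).

\bibitem[FLPSW]{FLPSW} P.~Fust, J.~Ludwig, A.~Pozzi, M.~Santos, H.~Wiersema, \emph{Real quadratic singular moduli and $p$-adic families of modular forms}, arXiv:2309.11974.

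\bibitem[GGM]{GGM} L.~Gehrmann, X.~Guitart, M.~Masdeu, \emph{Evaluation of Bianchi rigid meromorphic cocycles at big ATR points}, arXiv:2511.21171.

\bibitem[GS]{GS} L.~Gehrmann, S.~Sprehe, \emph{On the abundance of rigid meromorphic cocycles for quadratic forms in four variables}, arXiv:2609.24309.

\bibitem[Ge]{Ge} D.~Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019).

\bibitem[GMX]{GMX} X.~Guitart, M.~Masdeu, X.~Xarles, \emph{A quaternionic construction of $p$-adic singular moduli}, arXiv:2010.06898.

\bibitem[Hi86]{Hi86} H.~Hida, \emph{Galois representations into $\mathrm{GL}_2(\Z_p[[X]])$ attached to ordinary cusp forms}, Invent. Math. 85 (1986).

\bibitem[Hi88]{Hi88} H.~Hida, \emph{On $p$-adic Hecke algebras for $\mathrm{GL}_2$ over totally real fields}, Ann. of Math. 128 (1988).

\bibitem[Hi89]{Hi89} H.~Hida, \emph{On nearly ordinary Hecke algebras for $\mathrm{GL}(2)$ over totally real fields}, Adv. Stud. Pure Math. 17 (1989).

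\bibitem[Hi06]{Hi06} H.~Hida, \emph{Hilbert modular forms and Iwasawa theory}, Oxford University Press, 2006.

\bibitem[JL]{JL} H.~Jacquet, R.~Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, 1970.

\bibitem[Ka]{Ka} N.~Katz, \emph{Higher congruences between modular forms}, Ann. of Math. 101 (1975).

\bibitem[Ki]{Ki} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[KM]{KM} S.~Kudla, J.~Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).

\bibitem[Se]{Se} J.-P.~Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970).

\bibitem[Sp]{Sp} S.~Sprehe, \emph{Antisymmetry of real quadratic singular moduli}, arXiv:2603.09764.

\bibitem[Ta]{Ta} R.~Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).

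\bibitem[TW]{TW} R.~Taylor, A.~Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995).

\bibitem[Wi]{Wi} A.~Wiles, \emph{On ordinary $\lambda$-adic representations associated to modular forms}, Invent. Math. 94 (1988).

\end{thebibliography}

\end{document}
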